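# When is a cluster category the singularity category of a finite-dimensional algebra?

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The field $k$ is algebraically closed. Call a dg algebra $\Gamma$ *of finite type* if it is smooth, connective ($H^{>0}\Gamma=0$), and $H^0\Gamma$ is finite-dimensional. Its cluster category is $\mathcal C(\Gamma)=\operatorname{per}\Gamma/\operatorname{pvd}\Gamma$, where $\operatorname{pvd}\Gamma$ consists of the modules with finite-dimensional total cohomology. For a noetherian algebra $B$, put $D_{\rm sg}(B)=D^b(\operatorname{mod}B)/\operatorname{per}B$. An equivalence between such categories will always mean a quasi-equivalence of the dg quotients.

### Known results

Let $R=\bigoplus_{i\le0}R_i$ be a locally finite graded bimodule $(d+1)$-Calabi–Yau algebra of $a$-invariant $a\ge1$. Put
$$A_R=(R_{j-i})_{1\le i,j\le a},\qquad U_R=(R_{j-i-1})_{1\le i,j\le a}.$$
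Hanihara [H1] proved that the formal dg algebra $(R,0)$ satisfies $\mathcal C(R,0)\simeq D_{\rm sg}(A_R\ltimes U_R)$, and that $A_R\ltimes U_R$ is $d$-Iwanaga–Gorenstein.

His orbit-category description was later extended to Adams graded dg algebras [H2]. Other finite-dimensional models are known for particular families:

- cluster categories attached to Coxeter group elements [ART] or to graded symmetric algebras [HI];
- cyclic quotient surface singularities [KK];
- certain cone singularities [KP].

Kalck, Klapproth and Pavic [KKP] showed that loops and 2-cycles in the quiver of a cluster-tilting object obstruct Gorenstein models. In the opposite direction, the singularity category of any proper connective dg algebra is a cluster category in the above sense [H3]. I know of no earlier general criterion for a finite-dimensional model to exist.

### New results

The main theorem gives such a criterion, with no formality, grading or Calabi–Yau hypothesis. Write $A/\!\!/e$ for the derived quotient by an idempotent, and $NK_1(\Lambda)=\ker(K_1(\Lambda[t])\to K_1(\Lambda))$.

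**Theorem A.** *Let $\Gamma$ be of finite type and $\Lambda=H^0\Gamma$. The following are equivalent.*

*(a) $\mathcal C(\Gamma)\simeq D_{\rm sg}(B)$ for some finite-dimensional algebra $B$.*

*(b) $\Gamma\simeq A/\!\!/e$ for some finite-dimensional algebra $A$ of finite global dimension.*

*(c) $\Lambda$ is a quotient of a finite-dimensional algebra of finite global dimension.*

*(d) $NK_1(\Lambda)=0$.*

*If $\operatorname{char}k=0$, they are also equivalent to*

*(e) $\operatorname{rad}\Lambda\subseteq[\Lambda,\Lambda]$, the linear span of the commutators.*

In Hanihara's setting $\Lambda=R_0$ has finite global dimension, so (c) holds.

Every finite-dimensional algebra occurs as some $H^0\Gamma$. Thus (e)⇒(c) is a converse to Lenzing's trace theorem [Le], which gives (c)⇒(e) and underlies the no loops theorem [Ig]. The case $\operatorname{rad}^2\Lambda=0$ of this converse is in [HZ].

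**Corollary 1.** *Let $\operatorname{char}k=0$. The cluster category of a Jacobi-finite quiver with potential is the singularity category of a finite-dimensional algebra if and only if the potential is rigid in the sense of* [DWZ].

For example, the Jacobi-finite potentials of closed surfaces are not rigid [La]. So the conclusion of [H1] does not extend to all Calabi–Yau dg algebras, even in the absence of loops and 2-cycles.

**Corollary 2.** *Let $\operatorname{char}k=0$, and let a finite group $G\subset GL(V)$ act freely on $V\setminus\{0\}$. Then $D_{\rm sg}(k[V]^G)\simeq D_{\rm sg}(B)$ for some finite-dimensional algebra $B$. This includes the Kleinian singularities of types $D$ and $E$.*

We also remove formality from Hanihara's theorem while keeping its Gorenstein conclusion.

**Theorem B.** *Let $R$ be as above, and let $\partial$ be any differential making it a dg algebra. Then $\mathcal C(R,\partial)\simeq D_{\rm sg}(B_\partial)$ for a $d$-Iwanaga–Gorenstein algebra $B_\partial\supset A_R$ with $B_\partial/A_R\cong U_R$ as bimodules. Moreover $B_0=A_R\ltimes U_R$.*

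I do not know whether $B$ in Theorem A can always be chosen Iwanaga–Gorenstein when $\Gamma$ is Calabi–Yau.

Theorem A is proved in three steps. Section 3 shows that a dg version of (b) depends only on $H^0\Gamma$. Section 4 derives that version from (d), using strong shift equivalence of matrices. Section 5 replaces dg algebras by ordinary ones.

## 2. Conventions and quoted results

Paths, and morphisms in linear categories, are composed from left to right. A linear category with finitely many objects is identified with an algebra. We write $J$ for the radical and $D=\operatorname{Hom}_k(-,k)$. A dg algebra is *proper* if its total cohomology is finite-dimensional. Idempotents of $H^0$ are made strict by passing to a quasi-isomorphic dg algebra.

A *dg quiver* is a dg path algebra $(kQ,d)$, where $Q$ is finite and its arrows have degrees $\le0$. It is smooth. A finite presentation of an algebra $\Lambda$ gives a dg quiver with $H^0=\Lambda$: take an arrow of degree $0$ for each generator and one of degree $-1$ for each relation.

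**(F1) Derived quotients** ([KY1, §2], [KY2, §7], [Ke, §3]). Let $\Sigma$ be connective.

- The dg algebra $\Sigma/\!\!/e$ is connective, has $H^0=H^0\Sigma/(e)$, and is smooth if $\Sigma$ is.
- Its derived category is the full subcategory of $\Sigma$-modules $M$ with $Me\simeq0$.
- A morphism $\Sigma\to\Sigma'$ is this quotient if it kills $e$ and its fibre lies in the localizing subcategory of left modules generated by $\Sigma e$.
- For a dg quiver and a sum of vertices $e$, the quotient is obtained by deleting these vertices.

The functor $\operatorname{per}\Sigma/\operatorname{thick}(e\Sigma)\to\operatorname{per}(\Sigma/\!\!/e)$ is fully faithful. Over a connective dg algebra, perfect modules are iterated extensions of shifted summands of free modules. So this functor is an equivalence when finitely generated projectives lift along $H^0\Sigma\to H^0\Sigma/(e)$, in particular when $H^0\Sigma$ is finite-dimensional.

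**(F2) Silting reduction** [IY, §3]. If $A$ is proper and connective, every silting object of $\operatorname{per}A/\operatorname{thick}(eA)$ lifts to an object $X$ with $X\oplus eA$ silting.

**(F3) Gluing** [LS, Theorem 3.24]. A triangular dg algebra $\begin{pmatrix}\Sigma_1&G\\0&\Sigma_2\end{pmatrix}$ is smooth if and only if $\Sigma_1,\Sigma_2$ are smooth and $G$ is a perfect bimodule.

**(F4) Square-zero extensions** [Lu, §7.4.1]. Let $\Sigma$ be connective, let $M,M'$ be finite-dimensional $H^0\Sigma$-modules, and let $m\ge0$. A class $\xi\in\operatorname{Ext}^{m+2}_\Sigma(M,M')$ classifies a square-zero extension $\Sigma_\xi\to\Sigma$ with fibre $(DM\otimes M')[m]$. This is compatible with pullback in $\Sigma$ and with maps of bimodules. Every proper connective dg algebra is obtained from its $H^0$ by finitely many such extensions: refine its Postnikov tower by composition series.

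**(F5) Strong shift equivalence** [BS]. Strong shift equivalence of square matrices over a ring $\Lambda$ is the equivalence relation generated by $ab\approx ba$, for rectangular $a,b$. Matrices $w,w'$ are strong shift equivalent if and only if $1-tw$ and $1-tw'$ are stably equivalent under elementary row and column operations over $\Lambda[t]$. In particular, if $NK_1(\Lambda)=0$, every nilpotent matrix is strong shift equivalent to $0$.

The following lemma is well known; compare [KY1].

**Lemma 2.1.** *Let $A$ be a smooth noetherian algebra. Suppose that $\Lambda=A/AeA$ is finite-dimensional and that finitely generated projective $\Lambda$-modules lift to $A$. Then $\mathcal C(A/\!\!/e)\simeq D_{\rm sg}(eAe)$.*

*Proof.* Let $\mathcal S=\operatorname{thick}(\operatorname{mod}\Lambda)\subset\operatorname{per}A=D^b(\operatorname{mod}A)$. Serre localization [Mi] gives $\operatorname{per}A/\mathcal S\simeq D^b(\operatorname{mod}eAe)$, sending $eA$ to $eAe$. By (F1), $\operatorname{per}A/\operatorname{thick}(eA)\simeq\operatorname{per}(A/\!\!/e)$, sending $\mathcal S$ onto $\operatorname{pvd}(A/\!\!/e)$. So both categories are $\operatorname{per}A/\operatorname{thick}(eA,\mathcal S)$. ∎

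## 3. Compactifications depend only on $H^0$

Call a dg algebra *compactifiable* if it is quasi-isomorphic to $A/\!\!/e$, with $A$ smooth, proper and connective. This is a connective version of the smooth categorical compactifications of Kontsevich and Efimov.

The property passes to derived quotients. Among dg algebras of finite type it is derived Morita invariant: use (F2) and replace $A$ by $\operatorname{REnd}(X\oplus eA)$.

**Lemma 3.1.** *Let $\Sigma$ be of finite type, and let $f$ be an idempotent with $\bar\Sigma=\Sigma/\!\!/f$ proper. Then $f\Sigma f$ is of finite type, and it is compactifiable if and only if $\Sigma$ is.*

*Proof.* Since $\Sigma$ is smooth, $\bar\Sigma$ is a perfect $\Sigma$-module. Hence $f\Sigma\oplus\bar\Sigma$ generates $\operatorname{per}\Sigma$. Since $\operatorname{RHom}(f\Sigma,\bar\Sigma)=0$, the algebra $\Sigma$ is derived Morita equivalent to
$$\begin{pmatrix}f\Sigma f&G\\0&\bar\Sigma\end{pmatrix},\qquad G=\operatorname{RHom}(\bar\Sigma,f\Sigma).$$
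By (F3), $f\Sigma f$ is smooth and $G$ is perfect.

Suppose $f\Sigma f\simeq A/\!\!/e$ is a compactification. By (F1) for $A^{\rm op}\otimes\bar\Sigma$, the bimodule $G$ lifts to a perfect $A$-$\bar\Sigma$-bimodule $\tilde G$. For $s\gg0$, the dg algebra $\begin{pmatrix}A&\tilde G[s]\\0&\bar\Sigma\end{pmatrix}$ is smooth, proper and connective. Its derived quotient by $e$ is derived Morita equivalent to $\Sigma$. So $\Sigma$ is compactifiable.

Conversely, suppose $\Sigma\simeq A/\!\!/e$ is a compactification. Lift $f$ to an idempotent orthogonal to $e$, and put $g=e+f$. Then $A/\!\!/g\simeq\bar\Sigma$ is proper, so $gAg$ is smooth by the first paragraph. Finally $gAg/\!\!/e\simeq f\Sigma f$. ∎

**Lemma 3.2.** *Let $\Gamma$ be connective, with $\Lambda=H^0\Gamma$ finite-dimensional and basic, and with $K=\Lambda/J$ perfect over $\Gamma$. Let $\Sigma\to\Gamma$ be a morphism from a dg quiver which is surjective on $H^0$ and sends vertices to primitive idempotents. Then it extends to a quasi-isomorphism after adding finitely many arrows of negative degree. In particular, $\Gamma$ is smooth.*

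*Proof.* An ideal of finite codimension in a finitely generated algebra is finitely generated. After adding arrows of degree $-1$, we may therefore assume $H^0\Sigma=\Lambda$. Put
$$C=\operatorname{cone}(\Sigma\to\Gamma),\qquad V=\operatorname{cone}(K\otimes^L_\Sigma K\to K\otimes^L_\Gamma K).$$
Then $\dim H^*V<\infty$.

Suppose $C$ is not acyclic, and let $H^{-p}C$ be its highest nonzero cohomology, so $p\ge1$. The fibre of $\Gamma\otimes^L_\Sigma\Gamma\to\Gamma$ has the same highest cohomology. Hence $V$ has highest cohomology
$$H^{-p-1}V=K\otimes_\Lambda H^{-p}C\otimes_\Lambda K.$$
Its dimension $r$ is positive, because $J$ is nilpotent.

Add $r$ arrows of degree $-p$, corresponding to generators of the bimodule $H^{-p}C$. This kills $H^{-p}C$. It replaces $V$ by the cone of a map $k^r[p+1]\to V$ that is bijective on $H^{-p-1}$. Thus $\dim H^*V$ decreases, and the process stops. ∎

### Factoring through a new vertex

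The next construction is a form of Higman's linearization trick. Let $\Sigma$ be a dg quiver of finite type and $j$ a vertex. Let $X$ be a semi-free left module with a finite basis $x_l\in e_{i_l}X$ in degrees $\le0$, and let $\phi:X\to\Sigma e_j$ be a morphism. Form the dg quiver $\Sigma^\sharp$ by adding:

- a vertex $v$ and a closed arrow $\beta:v\to j$ of degree $0$;
- arrows $x_l:i_l\to v$, with the differential of $X$;
- arrows $y_l:i_l\to j$, with $dy_l=\phi(x_l)-x_l\beta-y(dx_l)$.

Here $y$ is the graded left linear map of degree $-1$ sending $x_l$ to $y_l$.

Let $g=1_\Sigma$. The algebra $g\Sigma^\sharp g$ is freely generated over $\Sigma$ by the $y_l$ and $x_l\beta$, hence also by the $y_l$ and $dy_l$. Therefore
$$g\Sigma^\sharp g\simeq\Sigma,\quad g\Sigma^\sharp e_v\simeq X,\quad e_v\Sigma^\sharp g\simeq e_j\Sigma,\quad e_v\Sigma^\sharp e_v\simeq k\oplus e_jX.\tag{1}$$
So $\Sigma^\sharp$ is of finite type. Since $\Sigma^\sharp/\!\!/g=k$, Lemma 3.1 shows that $\Sigma^\sharp$ is compactifiable if and only if $\Sigma$ is.

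**Lemma 3.3.** *In the situation of Lemma 3.2, if $\Sigma$ is compactifiable then so is $\Gamma$. In particular, a dg algebra of finite type is compactifiable if its $H^0$ has an acyclic quiver.*

*Proof.* By Lemma 3.2 it suffices to add one arrow $y:i\to j$, with $dy=z$ of degree $-m\le0$. Take $X=\Sigma e_i[m]$, with $\phi$ sending the generator to $z$. The enlarged dg quiver is $\Sigma^\sharp/\!\!/e_v$, which is compactifiable. For the last assertion, let $\Sigma$ be the path algebra of the acyclic quiver. ∎

Arrows of degree at most $-2$ can also be removed.

**Lemma 3.4.** *Let $A$ be a proper dg quiver, and let $\Sigma\subset A$ be generated by the arrows of degrees $0$ and $-1$. Then $\Sigma$ is compactifiable.*

*Proof.* Add the remaining arrows one at a time, in order of decreasing degree, to get $\Sigma=A_0\subset\dots\subset A_r=A$. We construct dg quivers $\Sigma_0=\Sigma$ and $\Sigma_{s+1}=\Sigma_s^\sharp$ with the following properties. Here $f$ is the sum of the original vertices and $e$ is the sum of the new ones.

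1. Deleting the new vertices from $\Sigma_s$ gives $A_s$.
2. $H^0(f\Sigma_se)=0$.
3. $H^0(e\Sigma_se)$ is triangular, with $k$ in each diagonal entry.

Suppose $\Sigma_s$ has been constructed. Let the next arrow go from $i$ to $j$ and have differential $z\in A_s$. The degree of $z$ is $-m$ with $m\ge1$. Lift $z$ to $\tilde z\in e_i\Sigma_se_j$. Then $d\tilde z$ lies in $I=\Sigma_se\Sigma_se_j$.

The left module $I$ is semi-free on the paths to $j$ which start at a new vertex and never meet one again. The differential of a basis element involves only basis elements of higher degree. So $d\tilde z$ lies in a dg submodule $I'$ generated by finitely many basis elements. Put
$$X=I'\oplus\Sigma_se_i\,x_0,\qquad |x_0|=-m,\qquad dx_0=d\tilde z.$$
Let $\phi$ be the inclusion on $I'$, let $\phi(x_0)=\tilde z$, and set $\Sigma_{s+1}=\Sigma_s^\sharp$.

After deleting all new vertices, the only added arrow that survives is $y_0$, and $dy_0=z$. This is property 1.

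The complex $fX$ is an iterated extension of $f\Sigma_se_i[m]$ and of summands of $f\Sigma_se[p]$ with $p\ge0$. Hence $H^0(fX)=0$. By (1), this gives property 2 and $H^0(e_v\Sigma_{s+1}e_v)=k$. For each earlier new vertex $u$ we also have $H^0(e_v\Sigma_{s+1}e_u)=H^0(e_j\Sigma_se_u)=0$. This gives property 3.

Now $\Sigma_r/\!\!/e=A$ is proper, so $e\Sigma_re$ is of finite type by Lemma 3.1. It is compactifiable by property 3 and Lemma 3.3. By Lemma 3.1, so is $\Sigma_r$, and hence so is $\Sigma$. ∎

Let $\mathcal Q$ be the class of quotients of the algebras $H^0A$, with $A$ smooth, proper and connective. It is closed under quotients, finite products, opposites and Morita equivalence.

**Proposition 3.5.** *A dg algebra $\Gamma$ of finite type is compactifiable if and only if $H^0\Gamma\in\mathcal Q$.*

*Proof.* Necessity is clear. Conversely, let $H^0A\to H^0\Gamma$ be surjective. We may assume both algebras are basic and, by Lemma 3.2, that $A$ is a dg quiver whose vertices are primitive idempotents.

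Take $\Sigma\subset A$ as in Lemma 3.4, and delete the vertices which vanish in $H^0\Gamma$. The resulting dg quiver $\Sigma'$ is compactifiable. Its arrows have degrees $0$ and $-1$, so the surjection $H^0\Sigma'\to H^0\Gamma$ lifts to a morphism $\Sigma'\to\Gamma$. Apply Lemma 3.3. ∎

## 4. Vanishing of $NK_1$ implies membership in $\mathcal Q$

All algebras in this section are ordinary and finite-dimensional. Write $C\sim C'$ if both or neither belong to $\mathcal Q$.

Let $X$ be a finite-dimensional left $C$-module, $Y$ a finite-dimensional right $C$-module, and $\mu:X\otimes Y\to C$ a bimodule map. The *elementary extension*
$$C\langle X,Y\rangle=\begin{pmatrix}C&X\\Y&k\oplus(Y\otimes_CX)\end{pmatrix}$$
has products $xy=\mu(x\otimes y)$ and $yx=y\otimes x$. Equivalently, it is the tensor algebra $T_{C\times k}(X\oplus Y)$ modulo the relations $xy=\mu(x\otimes y)$.

**Lemma 4.1.**

1. *$C\langle X,Y\rangle\sim C$.*
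2. *The pushout of $C\subset C\langle X,Y\rangle$ along a linear functor $C\to C'$ that is injective on objects is an elementary extension of $C'$.*
3. *Let $v$ be a vertex of a basic algebra $E$, and let $f=1-e_v$. If $e_vJ$ has a presentation by modules in $\operatorname{add}fE$, then $E$ is an elementary extension of $fEf$. The same holds with left modules.*

*Proof.* (1) There is a finite presentation with no generator and no relation from the new vertex to itself. The corresponding dg quiver $\Sigma$ satisfies $\Sigma/\!\!/1_C=k$. Apply Lemma 3.1 and Proposition 3.5.

(2) By the tensor algebra presentation, the pushout is $C'\langle C'\otimes_CX,\ Y\otimes_CC'\rangle$.

(3) The multiplication map $Mf\otimes_{fEf}fE\to M$ is bijective for $M\in\operatorname{add}fE$. By right exactness it is bijective for $M=e_vJ$. Hence $e_vJe_v=e_vEf\otimes_{fEf}fEe_v$. ∎

**Lemma 4.2.** *Let $C$ be basic and $f$ a sum of vertices. If $x\in Cf$ and $fCx=0$, then $C\sim C/CxC$. The same holds if $x\in fC$ and $xCf=0$.*

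*Proof.* By symmetry, treat the first case. If $x\ne0$, then $CxC$ contains a nonzero element $x'\in e_lCe_j$ with $Jx'=0$, where $j$ belongs to $f$ and $l$ does not. By induction on $\dim C$, it suffices to prove $C\sim\bar C$, where $\bar C=C/x'C$.

The module $e_lJ$ is a right $\bar C$-module. Form $E=\bar C\langle\bar Ce_l,\ e_lJ\rangle$, with $\mu$ given by multiplication, and call the new vertex $v$. Then $E\sim\bar C$. The corner of $E$ that omits $l$ is isomorphic to $C$, with $v$ playing the role of $l$.

Left multiplication by $x'\in e_vEe_j$ and by the element $e_l\in\bar Ce_l$, viewed in $e_lEe_v$, gives an exact sequence
$$e_jE\longrightarrow e_vE\longrightarrow e_l\operatorname{rad}E\longrightarrow0.$$
Indeed, the second map is the projection $e_lJ\oplus e_lCe_l\to e_l\bar J\oplus e_l\bar Ce_l$, whose kernel is $x'C\oplus x'Ce_l=x'E$. Since $j\ne l$, Lemma 4.1(3) applies at $l$ and gives $E\sim C$. ∎

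Let $w$ be an endomorphism of an object $u_0$ of a linear category $C$, with $w^{n+1}=0$ and $n\ge1$. Define $C\{w\}_n$ by adding objects $u_1,\dots,u_n$ and arrows $\alpha_s:u_{s-1}\to u_s$, $\beta_s:u_s\to u_{s-1}$, subject to
$$\alpha_1\beta_1=w,\qquad \alpha_{s+1}\beta_{s+1}=\beta_s\alpha_s\quad(1\le s<n),\qquad \beta_n\alpha_n=0.\tag{2}$$
Moving the $\beta$'s to the left shows that it is spanned by the elements
$$\beta_s\cdots\beta_1\,c\,\alpha_1\cdots\alpha_{s'}\quad(c\in C),\qquad \beta_s\cdots\beta_{r+1}\alpha_{r+1}\cdots\alpha_{s'}\quad(r\ge1).\tag{3}$$
In particular it is finite-dimensional.

**Lemma 4.3.** *Let $a:p\to q$ and $b:q\to p$ be morphisms between distinct objects of $C$, with $(ab)^{n+1}=0$ and $(ba)^{n+1}=0$. Then $C\{ab\}_n\sim C\{ba\}_n$.*

*Proof.* We construct a common iterated elementary extension.

Consider the integer intervals $[i,j]$ with $0\le j-i\le N$. Let there be one basis morphism $[i,j]\to[i',j']$ when
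$$i\le i',\qquad j\le j'\le i+N,$$
and none otherwise. A composite of basis morphisms is the basis morphism if that exists, and is zero otherwise. Let $\mathcal I_{N,r}$ be the orbit category under translation by $r$.

The category $\mathcal I_{n,1}$ is the Auslander algebra of $k[w]/(w^{n+1})$. Its usual mesh presentation is (2), with $u_s=[0,s]$.

Take $N=2n+1$ and $\mathcal P=\mathcal I_{N,2}$. Let $\mathcal P_0$ be the full subcategory on $[0,0]$ and $[1,1]$. It is generated by two arrows $a,b$ with relations $(ab)^{n+1}=(ba)^{n+1}=0$. So there is a functor $\mathcal P_0\to C$.

Let $\mathcal P^{\rm ev}$ be the full subcategory on $[1,1]$ and the intervals with both ends even. The even intervals span a copy of $\mathcal I_{n,1}$. Morphisms from even intervals to $[1,1]$ factor uniquely through $a$, and morphisms in the other direction factor uniquely through $b$. Also $\operatorname{End}[1,1]=k[ba]/((ba)^{n+1})$. Thus $\mathcal P^{\rm ev}$ is presented over $\mathcal I_{n,1}$ by $a,b$ and the relations $ab=w$, $(ba)^{n+1}=0$. Consequently
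$$C\sqcup_{\mathcal P_0}\mathcal P^{\rm ev}=C\{ab\}_n.$$

We claim that $\mathcal P$ is an iterated elementary extension of $\mathcal P^{\rm ev}$. We remove the other objects one at a time and check Lemma 4.1(3) in the remaining category.

*First remove the $v=[i,j]$ with $i<j$ and $j$ odd, in order of decreasing length.* The longer intervals ending at $j$ are already gone. So every nonidentity basis morphism into $v$ factors through $v'=[i,j-1]$. The kernel of $\operatorname{Hom}(-,v')\to\operatorname{Hom}(-,v)$ is spanned by the basis morphisms whose source has left end $j-1-N$. It is generated by the one with source $v''=[j-1-N,j-1]$. Both $v'$ and $v''$ have even right end, so they are present and are not translates of $v$.

*Then remove the $v=[i,j]$ with $i$ odd and $j$ even, in order of decreasing length.* Every nonidentity basis morphism out of $v$ factors through the even interval $v'=[i+1,j]$. The kernel of $\operatorname{Hom}(v',-)\to\operatorname{Hom}(v,-)$ is supported on intervals with right end $i+N+1$. This number is odd, so the kernel is supported on the single object $[1,1]\ne v$.

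This proves the claim. By Lemma 4.1(1) and (2), $C\sqcup_{\mathcal P_0}\mathcal P\sim C\{ab\}_n$. Translation by $1$ interchanges $a$ and $b$, and gives $C\sqcup_{\mathcal P_0}\mathcal P\sim C\{ba\}_n$. ∎

**Lemma 4.4.** *Let $\Lambda$ be basic, $e$ a vertex, and $z\in eJe$ with $Jz=zJ=0$. Then $\Lambda\{z\}_n\sim\Lambda/kz$.*

*Proof.* Put $E=\Lambda\{z\}_n$ and $f=1_\Lambda$. Give the $\alpha_s,\beta_s$ weight $1$, and give elements of $J^m$ weight at least $2m$. Rewriting into the form (3) does not lower weight. So these elements generate a nilpotent ideal, and $E$ is basic with the evident vertices.

By (3), $\alpha_1Ef=z\Lambda$. Hence $p\alpha_1Ef=0$ for $p\in Je$. By Lemma 4.2 we may factor out $Je\,\alpha_1$ and, dually, $\beta_1eJ$, without changing membership in $\mathcal Q$.

In the resulting quotient, (3) shows that $\operatorname{End}(u_n)$ is spanned by the powers of $\beta_n\alpha_n=0$. So it equals $k$. Lemma 4.2, applied at the vertex $u_n$, now lets us factor out $\beta_n$ and $\alpha_n$. What remains is the product of $k$ with the same quotient for $n-1$. Continuing, we reach $k^n\times\Lambda/kz$. ∎

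**Proposition 4.5.** *If $NK_1(\Lambda)=0$, then $\Lambda\in\mathcal Q$.*

*Proof.* Assume $\Lambda$ is basic, and induct on its dimension. The semisimple case is clear. Otherwise choose $0\ne z\in e_iJe_j$ with $Jz=zJ=0$. Invertible matrices lift modulo nilpotent ideals, so $NK_1(\Lambda/kz)=0$. By induction $\Lambda/kz\in\mathcal Q$. If $i\ne j$, Lemma 4.2 finishes the proof.

Let $i=j$. By (F5), the endomorphisms $z$ and $0$ of the projective at $i$ are joined by a finite chain of moves $ab\approx ba$ among endomorphisms of finitely generated projective modules. (One such move passes between the projective at $i$ and the free module.) All terms of the chain are nilpotent. Choose $n\ge1$ such that their $(n+1)$-st powers vanish.

Enlarge $\Lambda$ to a Morita equivalent category with a separate object for each intermediate term. This does not change the Morita classes of $\Lambda\{z\}_n$ and $\Lambda\{0\}_n$. Lemmas 4.3 and 4.4 give
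$$\Lambda/kz\ \sim\ \Lambda\{z\}_n\ \sim\ \Lambda\{0\}_n\ \sim\ \Lambda.\qquad∎$$

## 5. From dg algebras to ordinary algebras

**Proposition 5.1.** *Every smooth proper connective dg algebra is quasi-isomorphic to $A/\!\!/e$, for an ordinary finite-dimensional algebra $A$ of finite global dimension.*

*Proof.* For proper connective dg algebras, write $\Sigma'\succ\Sigma$ if $\Sigma$ is obtained from $\Sigma'$ by a finite sequence of derived quotients, each by an idempotent whose corner is $k$.

For a single step with idempotent $v$, we have $\Sigma=\operatorname{cone}(\Sigma'v\otimes v\Sigma'\to\Sigma')$, which is a perfect $\Sigma'$-module. As in Lemma 3.1, $\Sigma'$ is derived Morita equivalent to a triangular algebra with diagonal $k,\Sigma$ and a proper bimodule. By (F3), $\Sigma'$ is smooth if $\Sigma$ is. So it suffices to find, for each proper connective $\Sigma$, an ordinary algebra $A\succ\Sigma$.

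The relation $\succ$ is compatible with square-zero extensions: if $\Sigma'\succ\Sigma$, then $\Sigma'_\xi\succ\Sigma_\xi$, where $\xi$ is pulled back. Indeed, in a single step $v$ annihilates the extending bimodule, so $\Sigma'_\xi v\simeq\Sigma'v$. The maps $\Sigma'_\xi\to\Sigma_\xi$ and $\Sigma'\to\Sigma$ have the same fibre, so (F1) applies.

By (F4) and induction, it remains to treat $\Lambda_\xi$, where $\Lambda$ is ordinary and $\xi\in\operatorname{Ext}^{m+2}_\Lambda(M,M')$. We induct on $m$. For $m=0$, the algebra $\Lambda_\xi$ is ordinary.

Let $m\ge1$ and $N=\Omega^2M$. The class $\xi$ factors through the canonical class $\zeta\in\operatorname{Ext}^2_\Lambda(M,N)$. Form the ordinary algebra
$$C=\begin{pmatrix}\Lambda_\zeta&DM\\N&k\end{pmatrix}.$$
Here $DM\otimes N\to\Lambda_\zeta$ is the inclusion of the square-zero ideal, and $N\cdot DM=0$. Let $v$ be the new idempotent and $S$ its simple module. Since $CvC\cong Cv\otimes vC$, we have $C/\!\!/v\simeq\Lambda$. The injective module $I=D(Cv)$ gives an extension $0\to S\to I\to M\to0$, with class $\gamma$.

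Over $C$, the class $\zeta$ factors through $\gamma$. To see this, write $\Lambda_\zeta=\Lambda\oplus(DM\otimes N)$ using a Hochschild cocycle $\zeta$. Let $p,q,h$ be the projections of $C$ onto $DM$, $N$ and $DM\otimes N$. Then $p$ and $q$ are 1-cocycles, $p$ represents $\pm\gamma$, and
$$h(cc')=h(c)c'+c\,h(c')+\zeta(c,c')+p(c)\otimes q(c').$$
So $\zeta=-p\cup q$ in cohomology.

It follows that $\xi$ is the composite of $\gamma$ with some $\eta\in\operatorname{Ext}_C^{m+1}(S,M')$. The class $\gamma$ gives a triangle of bimodules
$$(Cv\otimes M')[m-1]\to(DS\otimes M')[m-1]\to(DM\otimes M')[m],$$
whose second map, up to sign, carries $\eta$ to $\xi$. By (F4) we obtain morphisms $C_\eta\to C_\xi\to\Lambda_\xi$.

The composite kills $v$. Its fibre is an extension of $Cv\otimes vC$ by $(Cv\otimes M')[m-1]$. Since $M'v=0$, we have $C_\eta v\simeq Cv$ and $vC_\eta v\simeq k$. By (F1), $C_\eta\succ\Lambda_\xi$. The induction hypothesis applies to $C_\eta$. ∎

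## 6. Proof of Theorem A and its corollaries

**Proof of Theorem A.** Condition (c) implies $\Lambda\in\mathcal Q$, and so does (d) by Proposition 4.5. In either case, Propositions 3.5 and 5.1 give (b). Condition (b) implies (c) by (F1), and implies (a) by Lemma 2.1.

*(a)⇒(d).* Nonconnective $K$-theory sends dg quotient sequences to fibre sequences [BGT]. Hence so does $NK$, the fibre of $K(-\otimes k[t])\to K(-)$.

We use the following case of [BL, Theorem 1.1]. Suppose a dg algebra $E$ has $H^{<0}E=0$, the ring $H^0E$ is commutative regular noetherian, and each $H^iE$ is projective over it on both sides. Then $K_i(H^0E)\cong K_i(E)$ for $i\ge0$.

The categories $\operatorname{pvd}\Gamma$ and $D^b(\operatorname{mod}B)$ are generated by their simple modules. So each is $\operatorname{per}E$ for some $E$ with $H^{<0}E=0$ and $H^0E=k^r$. Applying the quoted result to $E$ and $E[t]$ shows that $NK_1$ vanishes on both categories. Also $NK_0(B)=NK_0(B/J)=0$. Now consider the exact sequences
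$$NK_1(D^b(\operatorname{mod}B))\to NK_1(D_{\rm sg}(B))\to NK_0(B),$$
$$NK_1(\operatorname{pvd}\Gamma)\to NK_1(\Gamma)\to NK_1(\mathcal C(\Gamma)).$$
With (a), they give $NK_1(\Gamma)=0$. The group $K_1$ of a connective dg algebra equals that of its $H^0$, so $NK_1(\Lambda)=0$.

*(c)⇒(e).* By Lenzing's theorem, every nilpotent element of a finite-dimensional algebra of finite global dimension is a sum of commutators. The radical of such an algebra maps onto the radical of any quotient.

*(e)⇒(d), in characteristic $0$.* Assume $\Lambda=K\oplus J$ is basic. Since $NK_1(K)=0$ and $J$ is nilpotent, $NK_1(\Lambda)$ lies in the image of the group $1+J[t]$. This group is the exponential of the nilpotent rational Lie algebra $J[t]$. So the logarithm identifies its abelianization with $J[t]/[J[t],J[t]]$.

By (e), $J=[J,J]+\sum_{i\ne j}e_iJe_j$. Hence the abelianization is generated by the elements $1+x$ with $x\in e_iJ[t]e_j$ and $i\ne j$. These are elementary automorphisms, so they vanish in $K_1(\Lambda[t])$. ∎

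**Proof of Corollary 1.** The completed Ginzburg dg algebra is connective, and its $H^0$ is the Jacobian algebra. Its simple modules are perfect [KeY], so it is of finite type by Lemma 3.2. Rigidity is by definition condition (e) for the Jacobian algebra. ∎

**Proof of Corollary 2.** Let $S=k[V]$, $A=S*G$ and $e=|G|^{-1}\sum_g g$. Then $A$ is smooth and noetherian, and $eAe\cong S^G$. The algebra $\Lambda=A/AeA$ is finite-dimensional because the action is free away from $0$. Its radical is the image of $S_{>0}*G$, and its projectives lift to $A$ through $kG$. By Lemma 2.1, $D_{\rm sg}(S^G)\simeq\mathcal C(A/\!\!/e)$.

We check (e). For a linear form $x$ and $s\in S$, we have $[x,sg]=(x-g(x))sg$. If $g\ne1$, then $1-g$ is invertible on linear forms, so $S_{>0}\,g\subseteq[A,A]$. For $s\in S_{>0}$ it follows that
$$s=|G|\,se-\sum_{g\ne1}sg\ \in\ AeA+[A,A].\qquad∎$$

## 7. Proof of Theorem B

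We construct a compactification directly. The use of cones below resembles the construction of absorbing algebras in [KP].

Write $\Gamma=(R,\partial)$, $A=A_R$ and $U=U_R$. We use the following facts from [MM] and [H1, §§4, 6]: $A$ has global dimension at most $d$, and $\operatorname{RHom}(U,U)=A$ over $A$ on either side. In particular $R_0$ has finite global dimension.

The minimal graded projective resolution of $R_0$ is finite. It has $P_0=R$ and
$$P_p\in\operatorname{add}\{R(l):1\le l\le a\}\qquad(p\ge1).\tag{4}$$
The upper bound holds because, by the Calabi–Yau property, the dual complex is a minimal resolution of a module concentrated in degree $a$.

**A tilting object.** Let $F_m=\bigoplus_{-m\le p\le0}R_p$, with $F_m=0$ for $m<0$. These are subcomplexes of $\Gamma$, and $F_mF_{m'}\subseteq F_{m+m'}$. So
$$T=(F_{i-j})_{0\le i,j\le a}$$
is a proper triangular dg algebra with diagonal entries $R_0$. It is smooth by (F3). For $i\ge0$, define right $T$-modules
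$$\mathcal O_i=(F_{i-j})_{0\le j\le a},\qquad X_i=\mathcal O_i/\mathcal O_{i-1}=(R_{j-i})_{0\le j\le a},$$
where $\mathcal O_{-1}=0$. For $i\le a$ we have $\mathcal O_i=e_iT$. Hence, for $1\le i\le a$, the complex $\operatorname{RHom}(X_i,M)$ is the fibre of $Me_i\to Me_{i-1}$.

Put $X=\bigoplus_{i=1}^aX_i[-i]$. This formula gives
$$\operatorname{RHom}(X_i[-i],X_l[-l])=R_{i-l}\oplus R_{i-l-1},$$
$$\operatorname{RHom}(\mathcal O_0,X_l[-l])=R_{-l},\qquad \operatorname{RHom}(X,\mathcal O_0)=R_0=\operatorname{REnd}(\mathcal O_0),$$
all concentrated in degree $0$. So $\mathcal O_0\oplus X$ is a tilting object. Its endomorphism algebra $\tilde A$ has finite global dimension. Let $e\in\tilde A$ be the projection onto $X$, and put $B_\partial=e\tilde Ae=\operatorname{End}(X)$.

**The equivalence.** Consider the dg ideal $H=(F_{i-j-1})$ and the quotient $\bar T=T/H=(R_{j-i})$. Send a graded $R$-module $M$ to the $\bar T$-module $(M_j)_{0\le j\le a}$, with $M_j$ in cohomological degree $j$. This functor is exact, sends $R(-i)$ to $X_i[-i]$, and kills $R_0(-i)$ for $i>a$.

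By (4), $X_i\in\operatorname{thick}(X_{i-1},\dots,X_{i-a})$ for $i>a$. Hence $X_i\in\operatorname{thick}X$ for all $i\ge1$.

Let $\mathcal O_\infty=\bigcup_i\mathcal O_i=(\Gamma,\dots,\Gamma)$. Then $\mathcal O_\infty/\mathcal O_0$ lies in the localizing subcategory generated by $X$, while $\operatorname{RHom}(X,\mathcal O_\infty)=0$. Therefore $\tilde A/\!\!/e\simeq\operatorname{REnd}(\mathcal O_\infty)$. Left multiplication
$$\Gamma\to\operatorname{REnd}(\mathcal O_\infty)\simeq\operatorname{RHom}(\mathcal O_0,\mathcal O_\infty)=\Gamma$$
is a quasi-isomorphism. Lemma 2.1 gives $\mathcal C(\Gamma)\simeq D_{\rm sg}(B_\partial)$.

**The structure of $B_\partial$.** The object $X$ is an $A$-$\bar T$-bimodule with $\operatorname{REnd}_{\bar T}(X)=A$. Since $e_iH\cong\mathcal O_{i-1}$ is projective, there is a triangle of bimodules
$$\bigoplus_{i=1}^aX_{i-1}[1-i]\to X\otimes_T^L\bar T\to X.$$
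Applying $\operatorname{RHom}_{\bar T}(-,X)$ gives an exact sequence of $A$-bimodules
$$0\to A\to B_\partial\xrightarrow{\ \pi\ }U\to0,$$
in which $A$ is a subalgebra. If $\partial=0$, the grading of $R$ gives an extra grading with $A$ in degree $0$ and $U$ in degree $-1$. Thus $B_0=A\ltimes U$.

Finally, consider the map of right $B_\partial$-modules
$$B_\partial\to\operatorname{RHom}_A(B_\partial,U),\qquad b\mapsto\pi(b\,\cdot).$$
It induces the isomorphisms $A\to\operatorname{RHom}_A(U,U)$ and $U\to\operatorname{RHom}_A(A,U)$, so it is an isomorphism. Hence $\operatorname{Ext}^p_{B_\partial}(-,B_\partial)=\operatorname{Ext}^p_A(-,U)=0$ for $p>d$. The same argument applies to left modules, so $B_\partial$ is $d$-Iwanaga–Gorenstein. ∎

For a non-formal example, take $R=k[x,y]$ with $|x|=-2$, $|y|=-5$, $\partial x=0$ and $\partial y=x^2$. This dg algebra is smooth, whereas its cohomology $k[x,y^2]/(x^2)$ is not.
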